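\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.}}{\ $\square$\bigskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Amenability and global decomposition of lightlike complete, spatially closed spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A spatially closed Generalized Robertson-Walker space which is lightlike complete and satisfies the null convergence condition has a virtually abelian fundamental group. We ask what remains of this fact when no symmetry is assumed. We prove that, in every dimension, a globally hyperbolic and lightlike complete spacetime with a compact Cauchy hypersurface which satisfies the null convergence condition has an amenable fundamental group. This is a cosmological singularity theorem with no expansion, genericity or asymptotic hypothesis. Moreover, if a finite covering has positive first Betti number, the universal covering decomposes globally as a warped product, possibly twisted. For linear fundamental groups, the two results give a Lorentzian version of the Cheeger-Gromoll structure theorem.
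\end{abstract}

\section{Introduction}

A spacetime satisfies the null convergence condition (NCC) if $Ric(w,w)\geq0$ for every lightlike vector $w$. It is the weakest of the classical energy conditions, and it is insensitive to the cosmological constant. Guti\'errez and Olea showed that, together with completeness, it turns a local Generalized Robertson-Walker (GRW) structure of a non compact manifold into a global one, provided that the reference frame is not parallel, \cite{GO}. Behind their argument is the fact that these hypotheses restrict the Ricci curvature of the fibre. For instance, the fibre of a lightlike complete GRW space with the NCC has non negative Ricci curvature. If it is compact, its fundamental group is virtually abelian and its universal covering splits, \cite{CG}. It is natural to ask whether the warped structure is needed for such a conclusion.

The known answers require further hypotheses. The fundamental group is finite for a class of asymptotically de Sitter spacetimes, \cite{AG}. In dimension four, a compact Cauchy hypersurface which expands in all directions is a spherical space unless the spacetime is lightlike incomplete, \cite{GL}, and the expansion hypothesis was relaxed in \cite{LRSS}. Suitable marginally trapped surfaces produce foliations by totally geodesic lightlike hypersurfaces, \cite{GL2}, and in dimension three such a foliation and the dominant energy condition imply flatness, \cite{GLO}. Under the stronger timelike convergence condition, the corresponding rigidity question is Bartnik's conjecture, \cite{Bartnik}, of which several proofs have recently been announced, see \cite{MO,GWL}.

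In this paper we assume only global hyperbolicity with a compact Cauchy hypersurface, lightlike completeness and the NCC. We prove that \emph{the fundamental group is amenable} (theorem \ref{main}). Thus, in any dimension, a closed universe with the NCC is singular if its Cauchy hypersurface admits a metric of negative curvature, has non zero simplicial volume, or has an infinite fundamental group with property (T). We also prove that if a finite index subgroup maps onto $\Z$, then the group is virtually abelian and the universal covering is a warped product, possibly twisted. The only infinite groups left undecided are the amenable ones with no such subgroup, and none of them is linear.

The difficulty is that there is no control of the metric which is uniform in time, so the Bishop inequality says nothing about the growth of the group. We replace it by an iteration. A union of past light cones and a union of future light cones meet in an edge. We enlarge the two unions alternately with randomly chosen cones, so that the area of the edge grows at most linearly while the enclosed volume grows exponentially. This contradicts the isoperimetric inequality of a non amenable group. Horizons may obstruct the iteration, and we show first that, when they do, the spacetime decomposes or its group is already amenable.

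Some ingredients come from earlier work. The comparison of areas along lightlike hypersurfaces is that of Hawking's area theorem, as used in \cite{Wall}, and the random covering is in the spirit of \cite{OW}. Lemma \ref{ray} is essentially \cite[Theorem 7.1]{EGP}, and the local foliation by walls follows \cite{G2,GL2}. Minimal past sets were introduced by Garc\'{\i}a-Heveling, see \cite{GWL}. The latter paper contains, under the timelike convergence condition, counterparts of lemmas \ref{early} and \ref{minimal} and a different analysis of graphs over a cylinder like the one in lemma \ref{bounded}.

\section{Preliminaries}

Throughout, $(M,g)$ is a smooth, connected, time oriented and globally hyperbolic Lorentzian manifold of dimension $n+1\geq3$ with a compact Cauchy hypersurface. Except in corollary \ref{sing}, it is lightlike complete and satisfies the NCC. We write $M=\R\times\Sigma$, where $t$ is a Cauchy temporal function whose slices $\Sigma_t$ are orthogonal to the $t$-lines, \cite{BS}, and we put $\Gamma=\pi_1(M)$. The same notation is used in any covering $M'$ of $M$. On each slab $|t|\leq T$ the geometry of $M'$ is uniformly bounded. A subset is \textit{bounded} if it is relatively compact in each slab. We call $x^{\pm}$ the point obtained by moving $x$ one unit up or down its $t$-line. Every statement has a time dual, which we use freely.

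A \textit{past region} is a non empty union $P$ of sets $I^-(c)$, where the $c$ are future inextendible causal curves. By the limit curve theorem, every point of the achronal hypersurface $\partial P$ is the origin of a future complete lightlike geodesic contained in $\partial P$, called a generator. Projections and preimages of past regions under coverings are past regions. We need two results of Galloway, \cite[Theorems 3.4, 4.1 and Lemma 4.2]{G1}.

\begin{theorem}\label{gal}
\begin{enumerate}
\item Let $P$ be a past region and let $N$ be either the boundary of a future region or a smooth lightlike hypersurface with expansion $\theta\leq0$. If $N$ is disjoint from $P$ and meets $\partial P$ at $x$, then $N=\partial P$ near $x$.
\item An inextendible achronal lightlike geodesic $\gamma$ (a line) lies in a smooth, closed, achronal and totally geodesic lightlike hypersurface, which is a component of both $\partial I^-(\gamma)$ and $\partial I^+(\gamma)$.
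\end{enumerate}
\end{theorem}

A \textit{wall} of $M'$ is a connected, closed, embedded and totally geodesic lightlike hypersurface $H$ such that $S=H\cap\Sigma_0$ is compact. All its sections are isometric, and the second fundamental form of $S$ in $\Sigma_0$ is bounded by that of $\Sigma_0$. Two walls which are tangent at a point coincide.

Let $\Lambda_H$ be the image of $\pi_1(H)$ in $\Gamma$ and $M_H$ the corresponding covering of $M$. The wall lifts to $M_H$, where it separates a future side from a past side, both with connected slices. In particular it is achronal there. In each slice the generators point towards the past side. We say that $H$ is \textit{future unbounded} or \textit{past unbounded} if that side is unbounded in $M_H$. Both things happen if and only if $S$ is not null homologous modulo $2$ in $M_H$.

\begin{lemma}\label{early}
Let $P$ be a past region with $\partial P\cap\Sigma_{t_0}$ compact. Then, for $t\ll0$, $\partial P\cap\Sigma_t$ is the slice of a finite, possibly empty, union of walls contained in $\partial P$.
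\end{lemma}

\begin{proof}
If $\partial P$ contains a line $\gamma$, then $I^+(\gamma)\cap P=\emptyset$, and theorem \ref{gal} shows that the component of $\partial P$ through $\gamma$ is a wall. The union $X$ of these components is open in $\partial P$. It is also closed, since a limit of lines is a line, so the components are finite in number. If $\partial P\setminus X$ contained points with $t\to-\infty$, their generators would cross the compact set $(\partial P\setminus X)\cap\Sigma_{t_0}$ and would subconverge to a line in $\partial P\setminus X$. Contradiction.
\end{proof}

\begin{lemma}\label{compact}
Let $H_i$ be achronal walls whose sections $S_i\subset\Sigma_0$ lie in a fixed compact set. After taking a subsequence, the $S_i$ converge smoothly, as graphs, to the section of an achronal wall.
\end{lemma}

\begin{proof}
Generators of the $H_i$ subconverge to a line. Let $H$ be its hypersurface. If $x_i\in H_i$ converge to $x\in H$ together with the tangent spaces, then the images under $\exp_{x_i}$ of small balls of $T_{x_i}H_i$ converge smoothly to $H$. The radius is locally uniform, so this propagates to all of $H$, and $H\cap\Sigma_0$ is compact. An achronal set meets each $t$-line at most once. Hence the local pieces form a single graph near $H\cap\Sigma_0$, whose section is the whole connected manifold $S_i$.
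\end{proof}

\begin{lemma}\label{minimal}
There is a $t$-line $\ell$ of $M$ such that $Q=I^-(\ell)$ has the following property: for each compact $Z\subset Q$ there is $T$ with $Z\subset I^-(y)$ for all $y\in Q\cap\{t\geq T\}$.
\end{lemma}

\begin{proof}
Fix a finite measure on $M$ with positive density. The measure of $I^-(\ell)$ is a lower semicontinuous function of $\ell\in\Sigma$, and we take a minimum. It is enough to treat $Z=\{x\}$ with $x\in\ell$. If there were $y_j\in Q\setminus I^+(x)$ with $t(y_j)\to\infty$, their $t$-lines would subconverge to a $t$-line $\ell_1\subset\overline Q\setminus I^+(x)$. Then $I^-(\ell_1)\subset Q$ would omit the open set $Q\cap I^+(x)$. Contradiction.
\end{proof}

We fix $\ell$, $Q$ and their time duals $\ell'$, $G=I^+(\ell')$. The set $W=Q\cap G$ is connected if it is not empty, because each of its points is joined inside $W$ to the final part of $\ell$.

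\section{Totally geodesic lightlike hypersurfaces}

Let $S$ be a compact, connected, acausal and spacelike submanifold of codimension two and $L$ a future lightlike normal field. An $L$\textit{-ray} is a future complete geodesic $\gamma$ issuing from $S$ with velocity $L$ such that $I^-(\gamma)\cap S=\emptyset$.

Rays are obtained as in Penrose's theorem. Suppose that $C\subset\Sigma_0$ is closed, has smooth compact boundary, and that $J^+(C)$ contains no slice. This is so when the complement of $C$ is unbounded. Then a limit of generators of $\partial J^+(C)$ is an outward normal geodesic $\gamma$ with $I^-(\gamma)\cap C=\emptyset$.

\begin{lemma}\label{ray}
If the expansion of $L$ is $\theta\leq0$ and there is an $L$-ray, then $\theta=0$ and the future geodesics with initial velocity $L$ form an embedded, totally geodesic lightlike hypersurface with boundary $S$.
\end{lemma}

\begin{proof}
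Let $P$ be the past of the ray. For small positive parameter these geodesics form a connected lightlike hypersurface with $\theta\leq0$, which is disjoint from $P$ and meets $\partial P$. By theorem \ref{gal} it lies in $\partial P$. Thus all the geodesics are generators of $\partial P$, so they neither meet nor have focal points. Completeness and Raychaudhuri's equation give $\theta\geq0$ along them, and then the second fundamental form vanishes.
\end{proof}

Let $H$ be a wall, seen in $M_H$, and $S=H\cap\Sigma_0$. A neighborhood of $S$ in $\Sigma_0$ has a foliation $S_r$, $|r|\leq r_0$, with $S_0=S$, such that on each leaf $\theta$ is positive, negative or identically zero. We recall why, \cite{AMS,G2}. The linearization of $\theta$ has a principal eigenvalue $\lambda$ with eigenfunction $\phi>0$. If $\lambda\neq0$, take the graphs of $r\phi$. If $\lambda=0$, the map $(w,c)\mapsto(\theta[w]-c,\int w)$ has invertible linearization. Thus the graphs of constant expansion near $S$ form a single smooth curve, with velocity $\phi$. We take $r>0$ on the past side, and $r_0$ so small that $\{0<r\leq r_0\}\subset I^-(H)$. The set $\{0\leq r\leq r_0\}$ is called the collar.

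We will also use the following observation. Take a regular covering of $M_H$, and let $D$ be the preimage of the past side, whose slices are connected. Let $C$ be a closed subset of the lifted collar which meets $D$. Then $J^+(C)$ meets $D\cap\Sigma_T$ for all $T>0$. Hence
\begin{equation}\label{R}
\begin{array}{c}
\text{if }D\cap\Sigma_T\not\subset J^+(C),\text{ there is a lightlike geodesic}\\
\text{in }D\cap\partial J^+(C)\text{ from }C\text{ to }\Sigma_T.
\end{array}
\end{equation}

\begin{lemma}\label{neighbor}
\begin{enumerate}
\item If $r>0$, then $\theta\leq0$ on $S_r$. If moreover $S_r$ has an $L$-ray, it is a section of a wall.
\item If $H$ is past unbounded or $\Lambda_H$ is not amenable, then the $S_r$ with small $r\geq0$ are sections of a smooth foliation by walls, and the section of any wall close enough to $H$ is one of the $S_r$, $|r|\leq r_0$.
\end{enumerate}
\end{lemma}

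\begin{proof}
$(1)$ The causal past of the part of $\Sigma_0$ beyond $S_r$ stays on the past side of $H$, so it contains no slice and $S_r$ has a past ray. If $\theta\geq0$, the dual of lemma \ref{ray} gives $\theta=0$ and the past half of a wall. Thus $\theta\leq0$ in any case. If there is an $L$-ray, lemma \ref{ray} gives $\theta=0$ and the future half.

$(2)$ We need an $L$-ray on each $S_r$. It exists if $H$ is past unbounded, so suppose that $\Lambda_H$ is not amenable. The expansion of a graph $r=d(y)$ is
\[
\theta[d]=\theta(d,y)-\mathcal{A}d+O\big((|d|+|\nabla d|)(|\nabla d|+|\nabla^2d|)\big),
\]
where $\mathcal A$ is an elliptic operator on $S$ without term of order zero. Let $\varrho>0$ solve $\mathcal A^*\varrho=0$, and let $\tilde S$ be the $\Lambda_H$-covering of $S$. For $\psi\in C_c^\infty(\tilde S)$, we have
\[
-\int\varrho\,\psi\mathcal A\psi\geq c\int|\nabla\psi|^2\geq c'\int\psi^2
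\]
by non amenability, \cite{Brooks}. So the principal Dirichlet eigenvalues of an exhaustion of $\tilde S$ stay away from zero. A limit of their eigenfunctions gives $h>0$ with $\mathcal Ah=-\kappa h$, $\kappa>0$. The Harnack and Schauder estimates give $|\nabla h|+|\nabla^2h|\leq Ch$. Moreover $\inf h=0$, since otherwise a limit of translates of $h$ would attain a positive minimum.

Fix a small $r_1>0$ and put $d_R=r_1(1-Rh)$ and $C_R=\{0\leq r\leq d_R\}$. Where $d_R\geq0$ we have $\theta[d_R]\leq-\frac{\kappa}{2}r_1Rh$. Given $T$, the set $\{Rh>1\}$ contains a very large ball if $R$ is large. So (\ref{R}) provides a geodesic normal to the graph of $d_R$ and without focal points before $\Sigma_T$. By completeness, $Rh\to0$ at its origin as $T\to\infty$. Translate these origins to a compact set. By Harnack's inequality $Rh\to0$ locally uniformly, and the limit geodesic is an $L$-ray of $\tilde S_{r_1}$. It projects to an $L$-ray of $S_{r_1}$.

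The resulting walls are disjoint, because for $t\geq0$ their closed future sides are the causal futures of strictly nested subsets of $\Sigma_0$, and dually. They form a smooth foliation, since the variation field $J$ has $g(J,L)$ constant and non zero along each generator. Finally, $\theta=0$ on the leaves forces $\lambda=0$, which gives the uniqueness.
\end{proof}

\begin{lemma}\label{bounded}
If $H$ is not past unbounded, then $\Lambda_H$ is amenable and does not map onto $\Z$.
\end{lemma}

\begin{proof}
Consider the walls of $M_H$ which carry its whole fundamental group and whose past side in $\Sigma_0$ lies in that of $H$. By lemma \ref{compact}, we can replace $H$ by one for which this side has least volume. Then no $S_r$ with $r>0$ is a section of a wall, and $\Lambda_H$ is amenable by lemma \ref{neighbor}.

We claim that a past region $P$ in the past side, whose closure meets the collar, contains $I^-(H)$. Let $r$ be the least value such that $S_r$ meets $\overline P$. If $r>0$, the generator from a contact point is an $L$-ray of $S_r$, which is impossible. So $r=0$, and theorem \ref{gal} gives $H\subset\partial P$ and the claim.

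Suppose that $\Lambda_H$ maps onto $\Z$. Take the corresponding covering, with deck transformation $\tau$, lifted wall $\hat H$, lifted section $\hat S$ and a function $x$ with $x\circ\tau=x+1$. Apply (\ref{R}) to the half collar $C=\{0\leq r\leq r_0,\ x\leq0\}$. Move the origins to a compact set by non negative powers of $\tau$, which enlarge $C$, and let $T\to\infty$. We get a past region $P_0\subset D$ which misses the interior of $C$ and whose closure meets the collar. By the claim, its projection contains $I^-(H)$.

Put $P^+=\bigcup_{j\geq0}\tau^jP_0$. Given a compact subset of $I^-(H)$, $P^+$ contains the part of its preimage where $x$ is large. Its closure misses $\hat H$, by theorem \ref{gal}, because $P^+$ misses the interior of $C$. Define $P^-$ with $-x$ in place of $x$, and put $P=\tau^{-j}P^+\cup\tau^jP^-$ with $j$ large.

Let $N$ be the lightlike hypersurface swept by short past directed normal geodesics from $H\cap\Sigma_1$, transversal to $H$. The future lightlike hypersurfaces of the $S_r$ cut it in sections with $\theta\leq0$. Use coordinates $(r,y)$ on $N$, with $y$ constant along the generators. For $j$ large, $P$ meets the lift of $N$ in a set $\{r>d(y)\}$, where $d$ is positive, small, and tends to zero at both ends of $\hat S$.

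The generators of $\partial P$ do not reach $\hat H$, so they are transversal to $N$. Past light cones with vertices on them give upper support functions for $d$. These have locally uniform $C^2$ bounds if the vertex is at a fixed time, and expansion at least $-\eps$ if it is far away. Hence $d$ is locally semiconcave and $\theta[d]\geq0$ almost everywhere.

Let $a^{ij}(r,y)$ be the inverse metric of the sections of $N$, and normalize their normal by $g(L,\partial_r)=1$. The normal of the graph is $L-a^{ij}d_j\partial_i-\frac12|\nabla d|^2\partial_r$. Therefore $\theta[d]-\theta(d,y)+a^{ij}d_{ij}$ is a polynomial of degree two in $\nabla d$ without constant term. Using a fixed metric on $S$ we obtain
\[
-a^{ij}(d,y)\nabla_i\nabla_jd+b^i(d,y)\nabla_id+C|\nabla d|^2\geq0,
\]
and by semiconcavity this holds in the sense of distributions. For each $r$, take the normalized $\varrho(r,\cdot)>0$ on $S$ for which $Z^i=\nabla_j(\varrho a^{ij})+\varrho b^i$ is divergence free. Multiply by $e^{-\mu d}\varrho(d,y)$, with $\mu$ a large constant. We get
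\[
-\nabla_j\big(e^{-\mu d}\varrho a^{ij}\nabla_id\big)+\nabla_i\int_0^de^{-\mu r}Z^i\,dr\geq c|\nabla d|^2 .
\]
The field in parentheses equals $\nabla_i\int_0^de^{-\mu r}\varrho a^{ij}dr+O(d)$. Test with cutoff functions $\psi$ whose derivatives are bounded and supported in two fundamental domains going to the two ends. Then
\[
c\int\psi|\nabla d|^2\leq C\int_{{\rm supp}\,d\psi}d\longrightarrow0 .
\]
So $d$ is constant. Contradiction.
\end{proof}

Let now $H_u$ be a smooth foliation by walls, with $u$ increasing to the future, and let $A(u)$ be the area of the sections of $H_u$. A section has a second lightlike normal $K$, with $K(u)=1$. We call $\underline\chi$ and $\underline\theta$ its second fundamental form and its expansion.

\begin{lemma}\label{kundt}
\begin{enumerate}
\item $H_u$ is foliated by sections $S_{u,s}$, $s\in\R$, which depend smoothly on $(u,s)$ and have constant expansion $\underline\theta=A'(u)/A(u)$.
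\item If $A'(u_0)\leq0$, then $A'(u)\leq0$ for $u>u_0$ close to $u_0$.
\item If the closure of a future region $F$ meets $H_u$ and misses one of its sections, then $A'(u)\leq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(1)$ Let $v$ be the affine parameter of $L=-\nabla u$, measured from $\Sigma_0$, and take coordinates $y$ constant along the generators. Then
\[
g=-2du\,(dv+w_idy^i+V\,du)+(g_u)_{ij}(y)\,dy^idy^j .
\]
Since $Ric(L,L)=0$, the NCC gives $Ric(L,X)=0$ for $X\perp L$. But $Ric(\partial_v,\partial_i)=\pm\frac12\partial_v^2w_i$, \cite{PZ}, so $w=w^0+v\omega$, with $w^0$ and $\omega$ independent of $v$. On a section $v=f(y)$ we have $K=\partial_u+Y_f$ modulo $L$, where $Y_f=(w^0+f\omega+df)^\sharp$. Hence
\[
\underline\chi=\tfrac12\big(\partial_ug_u+\mathcal L_{Y_f}g_u\big),\qquad \underline\theta=\tfrac12{\rm tr}\,\partial_ug_u+div\,Y_f .
\]
In particular $\int\underline\theta=A'(u)$ on every section. The adjoint of $f\mapsto div(df+f\omega)$ has only the constants in its kernel. So the range of this operator consists of the functions of mean zero, and its kernel is spanned by a function $\rho>0$ with $\int\rho=1$. Take the solution $f_0$ of $\underline\theta=A'/A$ with $\int f_0=0$, and put $S_{u,s}=\{v=f_0+s\rho\}$.

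$(2)$ By Raychaudhuri's equation, the future $K$-geodesics from $S_{u_0,0}$ cut the nearby leaves in sections with $\underline\theta\leq0$.

$(3)$ There is a least $s$ such that $S_{u,s}$ meets $\overline F$, and this section misses $F$. The past generator of $\partial F$ from a contact point is therefore normal to it and has no focal point. It is not tangent to $H_u$, by the choice of $s$. So it is a past complete $K$-geodesic, and $\underline\theta\leq0$.
\end{proof}

\section{Global decompositions}

We say that $M$ \textit{decomposes} if $\Gamma$ contains $\Z^k$ with finite index, for some $k\geq1$, and there are a compact, simply connected Riemannian manifold $(N,g_N)$ and a function $\rho>0$ on $N$ such that one of the following holds.
\begin{enumerate}
\item $k\geq2$ and the universal covering is the warped product $N\times\R^{k+1}_1$, with metric $g_N+\rho\,(-dx_0^2+dx_1^2+\dots+dx_k^2)$.
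\item $k=1$ and the universal covering is $B\times N$, with metric
\begin{equation}\label{twist}
\rho\,g_B+g_N(dy+\eta\,\xi,\ dy+\eta\,\xi).
\end{equation}
Here $(B,g_B)$ is a Lorentzian surface diffeomorphic to $\R^2$, $d\eta$ is its area form, and $\xi$ is a Killing field of $N$ with $\xi(\rho)=0$.
\end{enumerate}

By the dual of lemma \ref{neighbor}, a future unbounded wall is the leaf $H_0$ of a foliation $H_u$, $u\geq0$, so $A'(0)$ has a well defined sign.

\begin{lemma}\label{cont}
If $H$ is future unbounded and $A'(0)\leq0$, then its whole future side in $M_H$ is foliated by walls. Moreover, the deck group of $M_H\to M$ is infinite and $H$ is past unbounded.
\end{lemma}

\begin{proof}
Extend the foliation as far as possible. By lemma \ref{kundt}(2), $A'\leq0$ throughout. The sections in $\Sigma_0$ have bounded area and bounded second fundamental form, hence intrinsic diameter at most some $\delta$. If they did not exhaust the future side, they would converge to the section of a future unbounded wall. By lemma \ref{neighbor}(2), the last leaves would belong to its local foliation, which continues beyond it. This is a contradiction. So the walls fill the future side of $\Sigma_0$, and hence the whole future side.

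This side of $\Sigma_0$ contains infinitely many points $x_j$ over the same point of $\Sigma$. Each one lies on a section which carries the whole fundamental group. So the image of $\pi_1(\Sigma_0,x_j)$ in $\Gamma$ is generated by loops of length at most $2\delta+1$. There are finitely many such subgroups, hence infinitely many of them coincide and the deck group is infinite. If the past side were bounded, $\Sigma_0$ would be quasi-isometric to a half line. Its isometries would then move a base point a bounded distance, which is impossible.
\end{proof}

\begin{theorem}\label{dec}
If a covering of $M$ contains a wall $H$ which is future and past unbounded, then $M$ decomposes.
\end{theorem}

\begin{proof}
We work in $M_H$. Let $S'=S_{0,s}$. For large $T$, the compact set $J^+(S')\cap\Sigma_T$ has a boundary point in the future side, whose slice is connected and unbounded. Letting $T\to\infty$ we get a $K$-ray, and dually a past one. Since $\underline\theta$ is constant, lemma \ref{ray} and its dual show that $\underline\theta=0$ and that $S'$ lies in a second wall, transversal to $H$. In particular $A'(0)=0$. By lemma \ref{cont} and its dual, $M_H$ is foliated by walls $H_u$, and $\Sigma_0\cong\R\times S$. The same argument applies to every leaf. So each $S_{u,s}$ is totally geodesic and lies in a transversal wall, which is again unbounded on both sides.

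A wall unbounded on both sides, whose future side contains the same end of $\Sigma_0$ as that of $H$, is a leaf. Indeed, it is tangent to a leaf at a maximum of $u$ on its section. Hence the transversal walls have the opposite orientation, and by the same reasoning they are the leaves of a second foliation, $\underline u=$ constant. The deck transformations which preserve the ends preserve both foliations. They form an infinite group acting properly on the line of leaves, so we may choose one of them, $\tau$, and the label $u\in\R$ so that $u\circ\tau=u+1$. Then $s\circ\tau=s$.

The $S_{u,s}$ are the fibres of a submersion onto $B=\{(u,s)\}=\R^2$, and $(u,\underline u)$ are also coordinates on $B$. Let $X$ and $Y$ be the horizontal lifts of $\partial_u$ and $\partial_{\underline u}$. They are lightlike, and their flows are isometries between fibres. In the notation of lemma \ref{kundt}, $X=K$ and $Y=\mu\rho\,\partial_v$, where $\mu$ is a function on $B$. Hence
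\[
g(X,Y)=-\mu\rho,\qquad [X,Y]=-\mu\,\xi,\qquad \xi=(d\rho+\rho\omega)^\sharp .
\]
Since $\int\rho=1$ on each fibre, these equations define $\mu$, $\rho$ and $\pm\xi$ in a way which is symmetric in $X$ and $Y$. Now, $\rho$ and $\xi$ are invariant under the flow of $Y$, so they are also invariant under that of $X$. Therefore $\xi$ is a Killing field of each fibre and $\xi(\rho)=0$. Put $g_B=-2\mu\,du\,d\underline u$ and take $\eta$ with $d\eta=\mu\,du\wedge d\underline u$. Adding $\eta\,\xi$ to the horizontal lifts gives a flat connection, which trivializes $M_H=B\times S$ and puts $g$ in the form (\ref{twist}), with $S$ in place of $N$.

Put $\bar g=g/\rho$ and $\varphi=-\frac{n-1}{2}\ln\rho$. On lightlike vectors,
\[
Ric=\overline{Ric}+\overline{Hess}\,\varphi+\tfrac1{n-1}d\varphi^2 .
\]
Apply this to $e\pm z$, where $e$ is horizontal and timelike, $z$ is vertical and both are $\bar g$-unitary, and add the two inequalities. O'Neill's formulas for a submersion with totally geodesic fibres give, on $(S,\bar g)$,
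\begin{equation}\label{BE}
\Big(Ric_S+Hess\,\varphi+\tfrac{1}{n-1}d\varphi^2\Big)(z,z)\ \geq\ \kappa_B+\tfrac12|\xi|^2+\tfrac12\bar g(\xi,z)^2,
\end{equation}
where $\kappa_B$ is the curvature of $B$ at an arbitrary point.

We claim that if $\kappa_B\leq0$ everywhere, then $B$ is the Minkowski plane. Write $g_B=-2du\,ds+a(u,s)du^2$. The function $a$ is $1$-periodic in $u$, and $\kappa_B=\frac12a_{ss}$. The curves $ds/du=a/2$ lift to inextendible causal curves of $M_H$, so they cannot remain in a region $s\gg0$, where $t>0$. Suppose that $\int_0^1a_s(u,s_0)du<0$ for some $s_0$. By concavity, $a\leq a(u,s_0)+a_s(u,s_0)(s-s_0)$. Comparison with the corresponding linear equation shows that a past directed solution starting at a large $s$ remains large. Contradiction. The opposite sign is excluded dually. So this integral vanishes for all $s_0$, and $a=a_0(u)+a_1(u)s$ with $\int_0^1a_1=0$. The function $p=\exp(\frac12\int a_1du)$ is periodic, and $\int p\,du$ and $s/p-\frac12\int(a_0/p)\,du$ are global lightlike Minkowski coordinates.

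In particular $\sup\kappa_B\geq0$, so the left side of (\ref{BE}) is non negative. This is the condition $CD(0,0)$. Wylie's theorem, \cite[Corollary 1.3, Theorem 1.5 and Section 4]{Wylie}, states that the universal covering of such a compact manifold is isometric to $N\times\R^{k-1}$, with $N$ compact and $\varphi$ a function on $N$, and that its fundamental group is virtually $\Z^{k-1}$. (If $\dim S=1$, then $e^\varphi$ is convex, hence constant.) If $k\geq2$, take $z$ in the Euclidean factor. Then (\ref{BE}) gives $\kappa_B\leq0$, so $B$ is the Minkowski plane and $\xi=0$.

Finally, $\tau$ followed by horizontal transport is an isometry of $S$, and the isometry group of $S$ has finitely many components. So a finite covering of $M$ has fundamental group $\pi_1(S)\times\Z$.
\end{proof}

\begin{proposition}\label{achronal}
If $M$ itself contains an achronal wall which is future unbounded, then $M$ decomposes.
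\end{proposition}

\begin{proof}
By lemma \ref{compact}, we can choose such a wall $H$ for which $I^+(H)\subset M$ has least measure. Let $\pi:M_H\to M$ be the projection, $F=I^+(H)\subset M_H$, and take the walls $H_u$, $0\leq u\leq u_0$, with $u_0$ so small that all of them meet $\overline F$. If $\overline F$ misses a section of some $H_u$, we conclude by lemmas \ref{kundt}(3) and \ref{cont} and theorem \ref{dec}.

Otherwise, by compactness, $\overline F$ contains a whole generator $\gamma$ of each $H_u$, and $H_u\subset\partial I^+(\gamma)\subset\overline F$. So the strip $O=\{0<u<u_0\}$ lies in $F$, and $\pi(O)$ is disjoint from $\pi(H)$ by achronality.

The map $\pi$ is injective on $O$. Indeed, if $\pi(y)=\pi(y')$, take a past directed timelike curve from $\pi(y)$ to $\pi(H)$. Its lifts from $y$ and $y'$ stay in $O$ until the end and finish on $H$, where $\pi$ is injective. So $y=y'$.

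Likewise, a past directed timelike curve from $\pi(H_{u'})$ to $\pi(H_u)$, with $0<u'\leq u<u_0$, never meets $\pi(H)$. It would lift to a curve in $O$ along which the label decreases, against the injectivity. Hence $\pi(H_u)$ is a future unbounded achronal wall, whose future is contained in that of $\pi(H)$ and omits an open set. Contradiction.
\end{proof}

\begin{proposition}\label{nowall}
Suppose that $M$ contains no achronal wall and does not decompose. Then $b_1(M)=0$, $Q$ contains a slice, $W\neq\emptyset$ and the image of $\pi_1(W)$ has finite index in $\Gamma$.
\end{proposition}

\begin{proof}
By lemma \ref{early}, every past region of $M$ contains all the early slices, and dually. So $Q\supset\{t\leq t_-\}$ and $G\supset\{t\geq t_+\}$ for some $t_\pm$, and $W\neq\emptyset$.

If $b_1(M)>0$, take an infinite cyclic covering, with $x\circ\tau=x+1$. A ray from a regular sublevel set $\{x\leq c\}\subset\Sigma_0$ gives a past region $P_0$ which misses this set. The translates of $P_0$ cover the early slices. So in each of these slices $P=\bigcup_{j\geq0}\tau^jP_0$ contains one end and misses the other. By lemma \ref{early}, its early boundary consists of walls, and one of their sections is not null homologous modulo $2$. That wall is unbounded on both sides, against theorem \ref{dec}.

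Suppose that the image of $\pi_1(W)$ has infinite index. In the corresponding covering, $W$ has a homeomorphic lift $W'$. The sets $P=I^-(W')$ and $F=I^+(W')$ are a past and a future region. A timelike curve from a point with $t>t_+$ to $W'$ projects into $W$, so $P\cap\{t>t_+\}\subset W'$. Dually, $F\cap\{t<t_-\}\subset W'$. Thus the late slices of $P$ have finite volume. Below each point of $P\cap\Sigma_{t+1}$ there is a ball of fixed radius in $P\cap\Sigma_t$, so $P$ is bounded.

By lemma \ref{early}, an early slice of $P$ is a compact domain bounded by sections of walls. One of them, $H$, is future unbounded. Otherwise, attaching their compact future sides to this domain would give a closed manifold covering the non compact slice. The late points $y$ of $H$ lie in $F$, because $y^-\in W'$. On the other hand, fix $x\in W'$. By the dual of lemma \ref{minimal}, for $t\ll0$ each point of $G\cap\Sigma_t$ is joined to the projection of $x$ by a timelike curve, which lies in $W$. Hence $\overline F\cap\Sigma_t\subset J^-(x)\subset P$, which misses $H$. Lemmas \ref{kundt}(3) and \ref{cont} and theorem \ref{dec} give a contradiction.
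\end{proof}

\section{Light cones and amenability}

In this section we suppose that $\Gamma$ is not amenable. Then the slices of the universal covering $\tilde M$ satisfy a linear isoperimetric inequality, \cite{Brooks}: for compactly supported Lipschitz functions and $s$ in a bounded interval,
\begin{equation}\label{iso}
\int_{\Sigma_s}|h|\leq C\int_{\Sigma_s}|dh| .
\end{equation}

For $0<\eps\leq1$, let $\mathcal P_{T,\eps}$ be the set of compactly supported Lipschitz functions $h\geq0$ on the slab $|t|\leq T+2$ of $\tilde M$ such that $\nabla h$ is future causal or zero almost everywhere and
\[
\Box h\geq-\eps\,|dt(\nabla h)|
\]
in the sense of distributions, where $\Box=div\,\nabla$. These functions do not increase towards the future. The time dual set is $\mathcal F_{T,\eps}$. If $h,h'\in\mathcal P_{T,\eps}$ take values in $[0,1]$, then $h\vee h'=h+h'-hh'$ is also in $\mathcal P_{T,\eps}$, because $g(\nabla h,\nabla h')\leq0$.

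Let $U$ be the unit normal of the slices. We put
\[
m(h)=\int_{\Sigma_0}h,\qquad \Phi_s(\psi,h)=\int_{\Sigma_s}\psi\,|U(h)|,\qquad I_a^b(\psi,h)=\int_{a<t<b}g(\nabla\psi,\nabla h).
\]
Note that $I_a^b(f,h)\geq0$ if $f\in\mathcal F_{T,\eps}$ and $h\in\mathcal P_{T,\eps}$. For Lipschitz $\psi\geq0$, the divergence theorem gives
\begin{align}
\Phi_b(\psi,h)-\Phi_a(\psi,h)&\geq I_a^b(\psi,h)-\eps\int_a^b\Phi_s(\psi,h)\,ds,\label{Gp}\\
\Phi_a(\psi,f)-\Phi_b(\psi,f)&\geq I_a^b(\psi,f)-\eps\int_a^b\Phi_s(\psi,f)\,ds.\label{Gf}
\end{align}
The fluxes are defined for almost every $s$ and have bounded variation in $s$. We use their right continuous representatives.

The sum $\langle h\rangle=\sum_{\alpha\in\Gamma}h\circ\alpha$ is a function on $M$ which satisfies the same inequalities. For $z\in M$, we call $n_h(z)$ the number of lifts of $z$ at which $h=1$.

By (\ref{Gp}), $e^{\eps s}\Phi_s(1,h)$ does not decrease. Hence $\Phi_s(1,h)\leq C\int_s^{s+1}\Phi_{s'}(1,h)ds'\leq C\int_{\Sigma_s}h$. The reverse inequality follows from (\ref{iso}), because $|dh|\leq|U(h)|$ on the slices. Since the flux almost increases and $h$ decreases, we get for $|s|\leq T$
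\begin{equation}\label{mass}
C_T^{-1}m(h)\leq\Phi_s(1,h),\ \int_{\Sigma_s}h\leq C_T\,m(h),\qquad \sup_{\Sigma_s}\langle h\rangle\leq C_T\,m(h).
\end{equation}
For the last estimate, note that the past of a point contains a ball of fixed radius in the slice one unit below it. Thus the last terms of (\ref{Gp}) and (\ref{Gf}) are at most $\eps C_T\sup\psi$ times the mass $m$. We write $O(\eps)$ for such terms. The parameter $\eps$ will always be chosen after the slab.

\begin{lemma}\label{cone}
Given $T$ and $\eps$, for each $q\in\tilde M$ with $t(q)$ large enough there is a non zero $\zeta\in\mathcal P_{T,\eps}$, which we call a cone with vertex $q$, such that $0\leq\zeta\leq1$, ${\rm supp}\,\zeta\subset J^-(q)$ and $\zeta(x^-)=1$ whenever $\zeta(x)>0$.

Moreover, for each compact $Z\subset Q$ there is $c_Z>0$ such that, if $T$ is large and $q$ lies over $\ell$, then $n_\zeta\geq c_Z\,m(\zeta)$ on $Z$.
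\end{lemma}

\begin{proof}
Let $p$ be above the slab. The hypersurface $\partial I^-(p)$ is Lipschitz. Outside the cut points, which have measure zero in it, it is smooth and ruled by geodesics ending at $p$. The gradient of the characteristic function of $I^-(p)$ is the measure $L\,ds\,dA$, where $L$ is their future tangent, $s$ its affine parameter and $dA$ the area element of the sections. Integrating by parts along each generator, from its cut point on, we see that the divergence of this measure is at least $\theta\,ds\,dA$. By the NCC, $\theta\geq-(n-1)/\lambda$, where $\lambda$ is the affine distance to $p$. If $dt(L)=1$, completeness and the compactness of $\Sigma$ show that $\lambda\to\infty$ uniformly on the slab as $t(p)\to\infty$. So $\theta\geq-\eps\,dt(L)$.

Let $\zeta$ be the average of these characteristic functions as $p=c(\sigma)$ runs over a segment of $t$-line of parameter length $\delta$ ending at $q$. The volume element is $|g(L,c')|\,d\sigma\,ds\,dA$, with $g(L,c')$ evaluated at the vertex. So $\nabla\zeta$ is the bounded field $L/(\delta|g(L,c')|)$ on the region swept by the cones, and zero elsewhere. Hence $\zeta\in\mathcal P_{T,\eps}$. The property of $x^-$ holds for small $\delta$, by compactness.

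Take $T_0$ as in lemma \ref{minimal}. By (\ref{mass}) there is $y\in\Sigma_{T_0+1}$ with $\langle\zeta\rangle(y)\geq c\,m(\zeta)$, where $c$ depends only on $T_0$. Then $y\in Q$ and $n_\zeta(z)\geq n_\zeta(y^-)\geq\langle\zeta\rangle(y)$ for $z\in Z$.
\end{proof}

We put $\bar\zeta=\langle\zeta\rangle/m(\zeta)$. The next lemma says that, on average, if the vertex of a very large cone lies in a union of future cones, then almost all its generators enter that union long before they reach the vertex.

\begin{lemma}\label{enter}
Let $\bar f_i$ be finite positive combinations of functions $\langle f\rangle$ with $f\in\mathcal F_{T_i,\eps_i}$, where $T_i\to\infty$, $\eps_i\to0$ and $\int_{\Sigma_0}\bar f_i$ is bounded. There is a constant $C_0$ with the following property. Given $\delta>0$ and $T>0$, there is $T^*$ such that for every $\eps$ we can find $T'\in[T,T^*]$, a cone $\zeta\in\mathcal P_{T^*,\eps}$ with vertex $q$ over $\ell$, as late as we wish, and arbitrarily large $i$, with
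\[
\bar f_i(q)\leq C_0,\qquad \Phi_{T'}\big(\bar f_i(q)-\bar f_i,\ \bar\zeta\big)\leq\delta .
\]
\end{lemma}

\begin{proof}
Take any $b>0$ and a cone over $\ell$ defined up to time $b$. By (\ref{Gf}) with $\psi=\bar\zeta$ and (\ref{mass}), for large $i$,
\begin{equation}\label{green1}
I_0^b(\bar f_i,\bar\zeta)\leq\Phi_0(\bar\zeta,\bar f_i)+O(\eps_i)\leq C_1,
\end{equation}
where $C_1$ does not depend on $b$. Let $x\in\ell$, and choose $b$ so that $x$ is in the past of every point of $Q\cap\{t\geq b-1\}$. Then $\psi=(\bar f_i(x)-\bar f_i)_+$ vanishes on the support of $\bar\zeta$ near $\Sigma_b$, and (\ref{Gp}) gives
\begin{equation}\label{green2}
\Phi_a\big((\bar f_i(x)-\bar f_i)_+,\bar\zeta\big)\leq I_a^b(\bar f_i,\bar\zeta)+O(\eps),\qquad 0\leq a<b .
\end{equation}
Take $a=0$. The $\bar f_i$ are uniformly bounded on $\Sigma_0$ and $\Phi_0(1,\bar\zeta)\geq c$. Hence $\limsup_i\bar f_i(x)$ is bounded independently of $x\in\ell$.

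Pass to a subsequence which converges at the points of $\ell$ with integer $t$. Let $k_\infty<\infty$ be the supremum of these limits, and put $C_0=k_\infty+1$. Then $\limsup_i\bar f_i(q)\leq k_\infty$ for every $q\in\ell$.

Fix an integer $J>4C_1/\delta$ and put $b_1=T$. Given $b_j$, choose $x_j\in\ell$ with $\lim_i\bar f_i(x_j)>k_\infty-\delta/(4C_{b_j})$, where $C_{b_j}$ is the constant in (\ref{mass}). Then choose $b_{j+1}>b_j$ so that (\ref{green2}) applies to $x_j$. Put $T^*=b_{J+1}$. Take a cone with small $\eps$, and then $i$ large. By (\ref{green1}), $I_{b_j}^{b_{j+1}}(\bar f_i,\bar\zeta)\leq\delta/4$ for some $j$. For $T'=b_j$, (\ref{green2}) shows that the required flux is at most
\[
\big(\bar f_i(q)-\bar f_i(x_j)\big)_+C_{b_j}+\delta/4+O(\eps)\leq\delta .
\]
\end{proof}

For $f\in\mathcal F_{T,\eps}$ and $h\in\mathcal P_{T,\eps}$ with values in $[0,1]$, and $-T\leq a\leq b\leq T$, define
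\[
E_a^b(f,h)=I_a^b(f,h)+\Phi_b(1-f,h)+\Phi_a(1-h,f).
\]
Think of $f$ and $h$ as characteristic functions of a future set and a past set. Then $E_a^b$ is the area of the edge where their boundaries meet, with the parts outside the slab slid along the generators to $\Sigma_a$ and $\Sigma_b$.

\begin{lemma}\label{edge}
Up to terms $O(\eps)$, the following statements hold.
\begin{enumerate}
\item $E_a^b(f,h)$ does not decrease when $[a,b]$ is enlarged.
\item $m(f)+m(h)\leq C\,E_0^0(f,h)$.
\item If $h'=h\vee\zeta_1\vee\dots\vee\zeta_p$, then $E_a^b(f,h')\leq E_a^b(f,h)+\sum_j\Phi_b(1-f,\zeta_j)$.
\item If $a\leq0$ and $b\geq1$, then $I_a^b(f,h)\leq C\,m(f)$.
\end{enumerate}
The constant $C$ does not depend on $T$.
\end{lemma}

\begin{proof}
$(1)$ Use (\ref{Gp}) with $\psi=1-f$ and (\ref{Gf}) with $\psi=1-h$.

$(2)$ We have $E_0^0\geq\int_{\Sigma_0}|d(f\vee h)|$, and we apply (\ref{iso}).

$(3)$ Inequality (\ref{Gf}) with $\psi=h'-h$ gives
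\[
I_a^b(f,h')+\Phi_a(1-h',f)\leq I_a^b(f,h)+\Phi_a(1-h,f)+O(\eps).
\]
Moreover $|U(h')|\leq|U(h)|+\sum_j|U(\zeta_j)|$.

$(4)$ By (\ref{Gf}), $I_0^b\leq\Phi_0(h,f)\leq C\,m(f)$. By (\ref{Gp}), $I_a^0\leq\Phi_s(f,h)$ for $s\in[0,1]$. Since $f$ increases and $h$ varies at most by $1$ along each $t$-line, $\int_0^1\Phi_s(f,h)ds\leq C\int_{\Sigma_1}f\leq C\,m(f)$.
\end{proof}

\begin{proposition}\label{zigzag}
If $\Gamma$ is not amenable, it cannot happen that $Q$ contains a slice, $W\neq\emptyset$ and the image of $\pi_1(W)$ has finite index.
\end{proposition}

\begin{proof}
Suppose that it happens. An \textit{ensemble} is a finitely supported positive measure on the pairs $(f,h)\in\mathcal F_{T,\eps}\times\mathcal P_{T,\eps}$ with values in $[0,1]$. We denote by $\E$ the integral with respect to it.

\medskip\noindent\textit{Step 1: expansion.} There are a finite set $Z\subset W$ and $\kappa>0$ such that, for every ensemble whose slab is large enough,
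\begin{equation}\label{exp}
\max_Z\E\,n_h\geq(1+2\kappa)\min_Z\E\,n_h,
\end{equation}
and the same holds for $n_f$.

Indeed, take loops in $W$, based at $z_0$, whose classes $\lambda_j$ generate a subgroup of finite index. This subgroup is not amenable, so $\sum_j|\Omega\triangle\Omega\lambda_j^{-1}|\geq c|\Omega|$ for all finite $\Omega\subset\Gamma$. Deform the loops in $W$ into chains of short timelike segments, and let $Z$ be the set of their vertices. For $\tilde z\in\tilde M$, put $\Omega(\tilde z)=\{\alpha:h(\alpha\tilde z)=1\}$. Then $\Omega(\lambda_j\tilde z_0)=\Omega(\tilde z_0)\lambda_j^{-1}$. The sets at the two ends of a lifted segment are nested, in an order which does not depend on $h$. Hence $c\,n_h(z_0)$ is at most a fixed sum of differences $n_h(z)-n_h(z')$ with $z,z'\in Z$. Integrating we get (\ref{exp}).

\medskip\noindent\textit{Step 2: random enlargement.} Take a sequence of ensembles with $T_i\to\infty$, $\eps_i\to0$ and $\E\,m(f)$ bounded. Fix $R>0$ and apply lemma \ref{enter} to $\bar f_i=\E\langle f\rangle$, with $\delta=1/(2R)$. We get $T'$, $\zeta$, $q$ and $i$, and we can suppose that $Z$ lies in the past of the projection of $q$.

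For each pair $(f,h)$ of the $i$-th ensemble, put $\Omega=\{\alpha:f(\alpha q)=1\}$. Keep each $\alpha\in\Omega$ independently with probability $p=\min\{1,R/m(\zeta)\}$. Let $h'$ be the $\vee$ of $h$ and the cones $\zeta_\alpha=\zeta\circ\alpha^{-1}$ which are kept. The pairs $(f,h')$ form a new ensemble, with $\E\,m(h')\leq\E\,m(h)+RC_0$.

On the support of $\zeta_\alpha$ we have $f\leq f(\alpha q)$ for every $\alpha\in\Gamma$. Therefore
\begin{equation}\label{cost}
\begin{split}
\E\sum_{\alpha\ {\rm kept}}\Phi_{T'}(1-f,\zeta_\alpha)&\leq p\,\E\sum_{\alpha\in\Gamma}\Phi_{T'}\big(f(\alpha q)-f,\zeta_\alpha\big)\\
&\leq R\,\Phi_{T'}\big(\bar f_i(q)-\bar f_i,\bar\zeta\big)\leq\tfrac12 .
\end{split}
\end{equation}

Let $z\in Z$ and $b=n_\zeta(z)\geq c_Zm(\zeta)$. For a lift $\tilde z$, let $r(\tilde z)\leq b$ be the number of $\alpha\in\Omega$ with $\zeta_\alpha(\tilde z)=1$. The sum of $r$ over all the lifts is $b|\Omega|$. The probability that $h'(\tilde z)=1$ is at least
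\[
1-(1-p)^r\geq\frac rb\big(1-(1-p)^b\big)\geq\frac rb\big(1-e^{-c_ZR}\big).
\]
Since $|\Omega|=n_f(q)\geq\max_Zn_f$, we conclude that
\begin{equation}\label{gain}
\min_Z\E\,n_{h'}\geq\big(1-e^{-c_ZR}\big)\max_Z\E\,n_f .
\end{equation}

\medskip\noindent\textit{Step 3: iteration.} Call a pair $(e,w)$ of positive numbers \textit{attainable} if, for all large $T$ and all $\eps$, there is an ensemble with
\[
\E\,E_{-T}^T(f,h)\leq e,\qquad \max_Z\,\max\{\E\,n_f,\E\,n_h\}\geq w .
\]
By lemma \ref{edge}(1) and (2), if $\eps$ is small in terms of $T$, such an ensemble has $\E(m(f)+m(h))\leq Ce$. So (\ref{mass}) gives
\begin{equation}\label{ceiling}
w\leq C'e,
\end{equation}
with a fixed constant $C'$.

We claim that $(e+1,(1+\kappa)w)$ is attainable if $(e,w)$ is. Take a sequence of ensembles with $T_i\to\infty$ and $\eps_i$ small in terms of $T_i$. After passing to a subsequence, the second condition is always realized by $n_f$ or always by $n_h$. Steps 1 and 2 have time duals, so we suppose that it is realized by $n_f$. Choose $R$ with $(1-e^{-c_ZR})(1+2\kappa)\geq1+\kappa$, and apply step 2. By (\ref{gain}) and (\ref{exp}), $\max_Z\E\,n_{h'}\geq(1+\kappa)w$. By lemma \ref{edge}(1) and (3) and (\ref{cost}),
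\[
\E\,E_{-T}^T(f,h')\leq\E\,E_{-T'}^{T'}(f,h)+\tfrac12+O(\eps+\eps_i)\leq e+1,
\]
provided that $\eps$ is small and $i$ is large. This proves the claim. Iterating it contradicts (\ref{ceiling}), as soon as some pair is attainable.

\medskip\noindent\textit{Step 4: the initial pair.} Let $f_i$ be future cones with vertices over $\ell'$, given by the dual of lemma \ref{cone}. Consider the ensembles consisting of the pair $(f_i,0)$ with weight $1/m(f_i)$. They have $\E\,m(f)=1$, and $\E\,n_f\geq w_0$ on $Z$ for a fixed $w_0>0$.

Take $T$ so large that $Z'=\{-T\leq t\leq-T+2\}\subset Q$, and apply step 2 with a value of $R$ to be chosen. Let $y\in\tilde M$ be a point with $f(y)>0$ and $-T\leq t(y)\leq-T+1$, so that $f(y^+)=1$. There are at least $c_{Z'}m(\zeta)$ elements $\alpha$ with $\zeta_\alpha(y^+)=1$. All of them belong to $\Omega$ and have $\zeta_\alpha(y)=1$. So the probability that $h'(y)<1$ is at most $e^{-c_{Z'}R}$, and
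\[
\E\,\Phi_{-T}(1-h',f)\leq C_T\,e^{-c_{Z'}R}\leq1
\]
if $R$ is large. With lemma \ref{edge}(4) and (\ref{cost}), this gives $\E\,E_{-T}^{T'}(f,h')\leq C+2$, where $C$ does not depend on $T$. By lemma \ref{edge}(1), $(C+3,w_0)$ is attainable.
\end{proof}

\section{Singularity theorems}

We can now prove the main result.

\begin{theorem}\label{main}
Let $M$ be a globally hyperbolic and lightlike complete spacetime of dimension at least three, with a compact Cauchy hypersurface, which satisfies the NCC. Then $\pi_1(M)$ is amenable. If moreover a subgroup of finite index maps onto $\Z$, then $M$ decomposes, and in particular $\pi_1(M)$ is virtually abelian.
\end{theorem}

\begin{proof}
Finite coverings satisfy the same hypotheses. So it is enough to show that, if $M$ does not decompose, then $\Gamma$ is amenable and $b_1(M)=0$.

Suppose that $M$ contains an achronal wall $H$. By proposition \ref{achronal} and its dual, both sides of $H$ in $M_H$ are bounded. So $\Lambda_H$ has finite index, and lemma \ref{bounded} gives both conclusions. If there is no achronal wall, they follow from propositions \ref{nowall} and \ref{zigzag}.
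\end{proof}

\begin{corollary}\label{sing}
Let $M$ be a globally hyperbolic spacetime of dimension at least three with a compact Cauchy hypersurface $\Sigma$, which satisfies the NCC. If one of the following conditions is true
\begin{enumerate}
\item $\pi_1(\Sigma)$ contains a non abelian free group, as happens when $\Sigma$ admits a metric of negative curvature,
\item $\pi_1(\Sigma)$ is infinite and has property (T),
\item $\Sigma$ has non zero simplicial volume,
\item $\pi_1(\Sigma)$ is linear or solvable, and it is not virtually abelian,
\end{enumerate}
then $M$ is lightlike incomplete.
\end{corollary}

\begin{proof}
In the first three cases the group is not amenable, see \cite{Gromov} for the third one. A finitely generated amenable linear group is virtually solvable, \cite{Tits}, and an infinite, finitely generated, virtually solvable group has a finite index subgroup which maps onto $\Z$.
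\end{proof}

\begin{corollary}
Let $M$ be a four dimensional spacetime as in theorem \ref{main}, with infinite fundamental group. Then either $M$ is flat or its universal covering is $B\times\mathbb S^2$ with a metric (\ref{twist}). In particular, a lightlike complete, globally hyperbolic and spatially closed perfect fluid, for which the sum of energy and pressure is non negative and not identically zero, has finite fundamental group.
\end{corollary}

\begin{proof}
An amenable fundamental group of a closed $3$-manifold is virtually solvable, \cite{AFW}, so $M$ decomposes. The manifold $N$ is compact, simply connected and of dimension $3-k$, so it is a point or a sphere. In both cases every point of $M$ has a lightlike vector with $Ric(w,w)=0$, and for a perfect fluid this means that energy and pressure add up to zero.
\end{proof}

\begin{example}
\emph{The compact hyperbolic quotients of the Milne universe are flat and future complete, so completeness in both time directions is necessary. The Nariai space $\mathbb S^2_1\times\mathbb S^2$ has $k=1$ and a non flat base $B$. If $N$ is a round sphere of dimension at least two and $\rho$ is $C^2$-close to $1$, the metric $g_N+\rho\,(-dx_0^2+\dots+dx_k^2)$ on $N\times\R\times\mathbb T^k$ is complete and satisfies the NCC. So the warping function cannot be removed from the conclusion.}
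\end{example}

\begin{remark}
\emph{Theorem \ref{main} does not decide the case of an infinite amenable group in which no finite index subgroup maps onto $\Z$. By the above proofs, such a group is not linear, solvable or the group of a closed $3$-manifold. Finitely presented examples have recently been announced, \cite{OAI}. We expect that they cannot occur here, so that $\pi_1(M)$ is always virtually abelian, but we have not proved it.}
\end{remark}

\end{document}
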